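\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rr}{\mathbf{r}}

\begin{document}
\title{An Exponential Strong Converse for Quantum Broadcast Channels with and without Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a finite-dimensional quantum broadcast channel with any number of receivers. The sender has a classical message for each subset of the receivers and a quantum message for each receiver, and may use inputs that are entangled across channel uses. The channel may have a quantum memory, provided that it is forgetful. We prove that at every rate vector outside the capacity region the probability of success decays exponentially in the blocklength. The proof needs no formula for the region. Special cases include all memoryless quantum broadcast channels, the classical and quantum capacities of all forgetful point-to-point channels, and indecomposable finite-state broadcast channels.
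\end{abstract}

\section{Introduction}
A strong converse states that codes operating above capacity fail with probability tending to one. We first recall what is known. Wolfowitz \cite{Wolfowitz} proved the strong converse for the discrete memoryless channel. Ahlswede, G\'acs and K\"orner \cite{AGK} proved it for the degraded broadcast channel with the blowing-up lemma. Kosut and Kliewer \cite{KK} related strong converses for classical networks to the effect of adding a link of low rate.

For channels with a classical input and a quantum output, the strong converse is due to Winter \cite{Winter} and to Ogawa and Nagaoka \cite{ON}. Entangled inputs resisted much longer. Recently, Cheng and Tomamichel \cite{CT} and Beigi and Tomamichel \cite{BT} obtained exponential strong converses for the classical and quantum capacities of every finite-dimensional memoryless channel with one receiver.

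Capacity regions of quantum broadcast channels were studied in \cite{YHD,DHL}. Cheng, Datta and Rouz\'e \cite{CDR} proved a strong converse when the input is classical and the channel is degraded. For channels with memory, Kretschmann and Werner \cite{KW} introduced the class of forgetful channels, the quantum counterpart of indecomposable finite-state channels, and found their classical and quantum capacities. Dorlas and Morgan \cite{DM} showed that the strong converse can fail for a channel with memory outside this class. We know of no earlier strong converse for the general quantum broadcast channel, or for the general forgetful channel even with one receiver.

Here we prove both, in a single theorem (Theorem \ref{t:main}). We show that a code whose probability of success is at least $2^{-\alpha n}$, for a small $\alpha>0$, can be replaced by a reliable code of almost the same rates.

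This plan, carried out through a quantum blowing-up lemma, is that of Beigi and Tomamichel \cite{BT}, and we claim nothing new for a memoryless channel with one receiver. Our blowing-up step replaces a projector by a polynomial of low degree, a device familiar from area laws \cite{AKLV}. Two further difficulties have to be met. With memory, the space of possible outputs is not a tensor product. With several receivers, one input must serve all of them, although each decoder is ignorant of the messages meant for the others. We handle both by tracking one quantity, the cost of expanding an operator into products of local operators.

Section \ref{s:model} defines the model, and Section \ref{s:prelim} collects the tools. Section \ref{s:blow} proves a blowing-up lemma for channels with memory. The strong converse is established for classical messages in Section \ref{s:classical} and in general in Section \ref{s:quantum}. Section \ref{s:app} gives applications.

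\section{Channel Model}\label{s:model}
All Hilbert spaces are finite-dimensional and logarithms are to base 2. We write $A^n$ for $A^{\otimes n}$ and usually omit identity factors. The symbol $\|\cdot\|$ denotes the Euclidean norm or the operator norm.

A channel with input $A$, memory $S$ and $K$ receivers is an isometry
\begin{equation}
V:S\otimes A\to O\otimes S,\qquad O=B_1\otimes\cdots\otimes B_K\otimes E .
\end{equation}
Receiver $k$ obtains $B_k$, the environment $E$ is lost, and the memory is passed to the next use. Thus $n$ uses define an isometry $V_n:S\otimes A^n\to O^n\otimes S$. The initial state of the memory is denoted by $\omega$, and the final memory is discarded. There is no feedback and no shared entanglement. We put $d=\max\{2,\dim A,\dim S,\dim O\}$.

Let $\Gamma_\ell(X)=\Tr_{O^\ell}V_\ell XV_\ell^\dagger$. The channel is \emph{forgetful} \cite{KW} if
\begin{equation}\label{e:forget}
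\lim_{\ell\to\infty}\ \min_{\Gamma'}\ \|\Gamma_\ell-\Gamma'\circ\Tr_S\|_\diamond=0,
\end{equation}
where the minimum is over channels $\Gamma'$ from $A^\ell$ to $S$, and $\Tr_S$ discards the initial memory. \emph{We assume (\ref{e:forget}) throughout.} It holds for a memoryless channel, where $\dim S=1$.

For each nonempty $I\subseteq\{1,\dots,K\}$ there is a message $m_I\in\mathbb Z_{M_I}$ meant for all receivers in $I$. The tuple $m=(m_I)$ is uniform on the group $\prod_I\mathbb Z_{M_I}$, and receiver $k$ wants $a_k(m)=(m_I)_{I\ni k}$. The sender also keeps, for each $k$, a register $F_k$ of $q_k\ge0$ qubits, which is to become maximally entangled with receiver $k$. Let $F=F_1\otimes\cdots\otimes F_K$.

A code of length $n$ consists of states $\rho_m$ on $F\otimes A^n$ and, for each $k$, a decoding channel from $B_k^n$ to an estimate register $\hat A_k$ and a $q_k$-qubit register $\hat F_k$. Let $\Phi$ be the projector on the standard maximally entangled state, and let
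\begin{equation}
T_m=\bigotimes_{k=1}^K\Big(\proj{a_k(m)}_{\hat A_k}\otimes\Phi_{F_k\hat F_k}\Big).
\end{equation}
The \emph{probability of success} $P_s(\omega)$ is the probability, averaged over $m$, that the final state passes the test $T_m$. We put $P_e(\omega)=1-P_s(\omega)$. This is a positive linear function of $\omega$, so
\begin{equation}\label{e:mixed}
P_e(\omega)\le d\,P_e(\omega_0)\quad\text{for all }\omega,
\end{equation}
where $\omega_0$ is the maximally mixed state.

A code has rate at least $\rr=((R_I),(Q_k))\ge0$ if $\log M_I\ge nR_I$ and $q_k\ge nQ_k$ for all $I,k$. The vector $\rr$ is \emph{achievable} if there are such codes for all large $n$ with $\max_\omega P_e(\omega)\to0$. The \emph{capacity region} $\mathcal C$ is the closure of the set of achievable vectors. We call $\rr$ \emph{weakly achievable} if, for every $\alpha>0$, there are such codes for infinitely many $n$ with $\max_\omega P_s(\omega)\ge2^{-\alpha n}$. The exponential strong converse is the statement that every weakly achievable vector lies in $\mathcal C$.

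Two operations do not decrease $P_s(\omega)$ for a given $\omega$. We may \emph{pad} a code with channel uses whose outputs are ignored. We may also \emph{delete} a message, by fixing $m_I$ at its best value or by discarding $F_k$ and $\hat F_k$.

Codes that transmit quantum states, judged by entanglement fidelity, are those for which $\rho_m$ is maximally mixed on $F$. They have the same capacity region. Indeed, if $T_m$ is passed with probability $p_m$, then the marginal of $\rho_m$ on $F$ has squared fidelity at least $p_m$ with the maximally mixed state. By Uhlmann's theorem, $\rho_m$ is within trace distance $\sqrt{1-p_m}$ of a state with that marginal. Our converse therefore covers such codes too.

\section{Preliminaries}\label{s:prelim}
\subsection{The weight of an operator}
We divide all systems among parties $0,1,\dots,K$. Party $k\ge1$ owns the copies of $B_k$ and the outputs of decoder $k$. Party $0$ owns everything else. An operator $X$, possibly between different spaces, has \emph{weight at most $w$}, written $\operatorname{wt}(X)\le w$, if
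\begin{equation}\label{e:weight}
X=\sum_jc_j\,X_j^{(0)}\otimes\cdots\otimes X_j^{(K)},\qquad c_j\ge0,\quad\sum_jc_j\le w,
\end{equation}
where the sum is finite and $X_j^{(k)}$ is a contraction between the systems of party $k$.

Weight is subadditive and submultiplicative. It is not increased by taking an adjoint or by tensoring with an identity. If $X$ maps a space of dimension $a$ to a space of dimension $b$, expansion in the matrix units of product bases gives
\begin{equation}\label{e:dim}
\operatorname{wt}(X)\le ab\,\|X\| .
\end{equation}
The next lemma says that an operator of small weight cannot hide much of what a receiver knows.

\begin{lemma}\label{l:tests}
Let $\operatorname{wt}(X)\le w$ and $\tau>0$. Let $(\Omega_y)$ be mutually orthogonal projectors on the input systems of party $k$. There are projectors $(\Pi_y)$ on the output systems of party $k$ such that
\begin{equation}
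\sum_y\Pi_y\le\tau^{-1},\qquad\|(1-\Pi_y)X\Omega_y\|^2\le w^2\tau .
\end{equation}
\end{lemma}
\begin{IEEEproof}
Using (\ref{e:weight}), put $\Theta_y=w^{-1}\sum_jc_jX_j^{(k)}\Omega_yX_j^{(k)\dagger}$, so that $\sum_y\Theta_y\le1$. Let $\Pi_y$ project on the eigenvalues of $\Theta_y$ larger than $\tau$. Then $\Pi_y\le\Theta_y/\tau$, which gives the first claim. If $v$ is a unit vector with $\Pi_yv=0$, the Cauchy--Schwarz inequality gives
\[
\|\Omega_yX^\dagger v\|\le\sum_jc_j\|\Omega_yX_j^{(k)\dagger}v\|\le w\,\langle v,\Theta_yv\rangle^{1/2}\le w\sqrt\tau .
\]
This is the second claim.
\end{IEEEproof}

\subsection{A polynomial of low degree}
The following fact is known from the approximation of the OR function \cite{BCWZ}. We include a proof.

\begin{lemma}\label{l:poly}
For every $\theta\in(0,1)$ there is $\beta>0$ such that, for all large $t$, some real polynomial $p$ of degree at most $\theta t$ satisfies $p(0)=1$ and $|p(i)|\le2^{-\beta t}$ for $i=1,\dots,t$.
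\end{lemma}
\begin{IEEEproof}
Let $h$ be the binary entropy function. Choose $\xi\in(0,\theta/4)$ with $h(\xi)<\theta\sqrt\xi/4$. Put $\nu=\lceil\xi t\rceil$ and $\mu=\lfloor\theta t/2\rfloor$, and let $C_\mu$ be the Chebyshev polynomial of degree $\mu$. Define
\[
p(x)=\frac{C_\mu(1+(\nu-x)/t)}{C_\mu(1+\nu/t)}\prod_{j=1}^{\nu}\Big(1-\frac xj\Big).
\]
Then $p(0)=1$, and $p$ vanishes at $1,\dots,\nu$. For an integer $\nu<i\le t$, the numerator has modulus at most 1, and the product has modulus $\binom{i-1}{\nu}\le2^{th(\nu/t)}$. The denominator is at least $\frac12(1+\sqrt\xi)^\mu\ge2^{\mu\sqrt\xi-1}$. Hence $\beta=\theta\sqrt\xi/8$ works for large $t$.
\end{IEEEproof}

\subsection{Two decoders}
By the inequality of Hayashi and Nagaoka \cite{HN}, for every finite family of projectors $(\Pi_y)$ there is a measurement $(\Lambda_y)$, the square-root measurement, with
\begin{equation}\label{e:HN}
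1-\Lambda_y\le2(1-\Pi_y)+4\sum_{y'\ne y}\Pi_{y'} .
\end{equation}
Quantum messages will be decoded from two complementary bases, following Renes and Boileau \cite{RB}. We write $\ket z$ for the standard basis of a register of qubits and $\ket{\tilde x}$ for its Hadamard basis.

\begin{lemma}\label{l:two}
Let $F'$ consist of $q$ qubits, and let $(\Lambda_{a,z})$ and $(\Lambda'_x)$ be measurements on a system $B$, with $z,x\in\{0,1\}^q$. There is a channel from $B$ to $\hat A\otimes\hat F$, depending only on these measurements, with the following property. Let $a$ be a label and $\Psi$ a unit vector on $F'$, $B$ and any further systems, and put
\[
\epsilon=1-\sum_z\langle\Psi,(\proj z\otimes\Lambda_{a,z})\Psi\rangle,\qquad
\epsilon'=1-\sum_x\langle\Psi,(\proj{\tilde x}\otimes\Lambda'_x)\Psi\rangle .
\]
Then the output fails the test $\proj a_{\hat A}\otimes\Phi_{F'\hat F}$ with probability at most $4(\epsilon+\epsilon')$.
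\end{lemma}
\begin{IEEEproof}
Let $\hat G$ be another $q$-qubit register. Define isometries on $B$ by
\[
U=\sum_{a',z}\ket{a'}_{\hat A}\ket z_{\hat F}\otimes\Lambda_{a',z}^{1/2},\qquad
U'=\sum_x\ket x_{\hat G}\otimes(\Lambda'_x)^{1/2},
\]
and isometries on $F'$ by
\[
C=\sum_z\ket a_{\hat A}\ket z_{\hat F}\otimes\proj z,\qquad
C'=\sum_x\ket x_{\hat G}\otimes\proj{\tilde x}.
\]
Since $\Lambda^{1/2}\ge\Lambda$ for $0\le\Lambda\le1$, we have $\|U\Psi-C\Psi\|^2\le2\epsilon$ and $\|U'\Psi-C'\Psi\|^2\le2\epsilon'$. The maps $U'$ and $C$ act on different systems. Hence $U'U\Psi$ is within $\sqrt{2\epsilon}+\sqrt{2\epsilon'}$ of
\[
CC'\Psi=2^{-q/2}\sum_{z,x}(-1)^{z\cdot x}\ket a_{\hat A}\ket z_{F'}\ket z_{\hat F}\ket x_{\hat G}\otimes\bra{\tilde x}\Psi .
\]
The channel applies $U'U$, then the phase $(-1)^{z\cdot x}$ on $\hat F\otimes\hat G$, and discards $\hat G$ and $B$. After the phase, the displayed vector passes the test with certainty. The failure probability is therefore at most $(\sqrt{2\epsilon}+\sqrt{2\epsilon'})^2\le4(\epsilon+\epsilon')$.
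\end{IEEEproof}

\subsection{Concatenation}
Weak achievability provides codes only along a subsequence of lengths. To reach all lengths we concatenate codes that work from every initial state, as in the sup-additivity arguments for finite-state channels \cite{Gallager,PWC}.

Consider a class of codes that is closed under padding and concatenation. We call it \emph{amplifiable} if for every $\gamma>0$ there are $\alpha>0$ and $\epsilon_n\to0$ with the following property. For large $n$, every code of length $n$ in the class with $\max_\omega P_s(\omega)\ge2^{-\alpha n}$ can be replaced by a code in the class that has length at most $(1+\gamma)n$, loses at most $\gamma n$ from each $\log M_I$ and each $q_k$, and has $\max_\omega P_e(\omega)\le\epsilon_n$.

\begin{lemma}\label{l:concat}
If $\rr$ is weakly achievable by codes of an amplifiable class, then $(1-\eta)\rr$ is achievable by codes of that class, for every $\eta\in(0,1)$.
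\end{lemma}
\begin{IEEEproof}
Fix $\gamma$ and the corresponding $\alpha$. Choose a large $n\ge1/\alpha$ for which $\epsilon_n\le1/2$ and there is a code of rate at least $\rr$ with $\max_\omega P_s(\omega)\ge2^{-\alpha n}$. Amplify this code and pad it to length $n_1=\lfloor(1+\gamma)n\rfloor$.

Given a large target length $n_3$, let $n_2=\lfloor n_3/(1+\gamma)\rfloor$. Concatenate $j=\lfloor n_2/n_1\rfloor$ copies of the amplified code, with independent messages, and pad to length $n_2$. Conditioned on the success of the earlier copies, the memory is in some state, so the next copy succeeds with probability at least $1/2$. Thus $P_s\ge2^{-j}\ge2^{-\alpha n_2}$.

Amplify a second time and pad to length $n_3$. As $n_3\to\infty$, the error tends to zero uniformly in $\omega$. The lower limit of the rates is, componentwise, at least
\[
\frac1{1+\gamma}\Big(\frac{(\rr-\gamma)^+}{1+\gamma}-\gamma\Big)^+ .
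\]
For small $\gamma$ this exceeds $(1-\eta)\rr$ in every component where $\rr$ is positive.
\end{IEEEproof}

\section{Blowing Up with Memory}\label{s:blow}
\subsection{Approximation by independent blocks}
We first show that a forgetful channel is exponentially close to a memoryless block channel followed by an operator of small weight. That operator need not be an isometry.

\begin{lemma}\label{l:blocks}
Let $\theta,\delta\in(0,1)$. There are an integer $L\ge1/\theta$, a space $Y$ divided among the parties with $\dim Y\le d^{L+2}$, and an isometry $\tilde V:A^L\to Y$ with the following property. For every $n=tL$ there is an operator $Z:S\otimes Y^t\to O^n\otimes S$ such that
\begin{equation}\label{e:blocks}
\|V_n-Z(1_S\otimes\tilde V^{\otimes t})\|\le(2\delta^\theta)^t,\qquad
\|Z\|\le(1+\delta)^t,\qquad\operatorname{wt}(Z)\le d^{11\theta n}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
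Choose $\ell\ge1$ and $\Gamma'$ so that the norm in (\ref{e:forget}) is less than $\delta^2$. Let $W:A^\ell\to G\otimes S$ be a Stinespring isometry of $\Gamma'$ with $\dim G\le d^{\ell+1}$. Then $V_\ell$ dilates $\Gamma_\ell$ with environment $O^\ell$, and $1_S\otimes W$ dilates $\Gamma'\circ\Tr_S$ with environment $S\otimes G$.

The continuity theorem of \cite{KSW} says that if two channels are at diamond distance less than $\delta^2$, then their Stinespring isometries, embedded in a large enough common environment, are within $\delta$ in norm after a unitary on that environment. Compressing this unitary gives a contraction $U:S\otimes G\to O^\ell$ with
\begin{equation}\label{e:KSW}
\|V_\ell-(U\otimes1_S)(1_S\otimes W)\|\le\delta .
\end{equation}

Let $L=\lceil\ell/\theta\rceil$ and $Y=G\otimes O^{L-\ell}\otimes S$. The isometry $\tilde V$ applies $W$ to the first $\ell$ inputs, and then applies $V_{L-\ell}$ to the resulting memory and the other inputs. Define two operators from $S\otimes Y$ to $O^L\otimes S$ by
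\[
Z_0=U\otimes1_{O^{L-\ell}\otimes S},\qquad
Z_1=\big(V_L-Z_0(1_S\otimes\tilde V)\big)(1_S\otimes\tilde V^\dagger).
\]
Then $V_L=(Z_0+Z_1)(1_S\otimes\tilde V)$ and $\|Z_0\|\le1$. By (\ref{e:KSW}), $\|Z_1\|\le\delta$. Applying (\ref{e:dim}) to $U$ and to $Z_1$ gives
\[
\operatorname{wt}(Z_0)\le d^{2\ell+2}\le d^{4\ell},\qquad\operatorname{wt}(Z_1)\le d^{2L+4}\le d^{6L}.
\]

For $J\subseteq\{1,\dots,t\}$, let $Z_J$ be the ordered product of $t$ factors in which the $j$th factor acts on the current memory and the $j$th copy of $Y$. That factor is $Z_1$ if $j\in J$ and $Z_0$ otherwise. Then
\[
V_n=\sum_JZ_J(1_S\otimes\tilde V^{\otimes t}),\qquad\|Z_J\|\le\delta^{|J|}.
\]
Put $Z=\sum_{|J|\le\theta t}Z_J$. The omitted terms have total norm at most $2^t\delta^{\theta t}$, and $\|Z\|\le\sum_J\delta^{|J|}=(1+\delta)^t$. Finally, $t\le\ell t\le\theta n$, so $\operatorname{wt}(Z)\le2^td^{4\ell t}d^{6L\theta t}\le d^{11\theta n}$.
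\end{IEEEproof}

\subsection{Choosing new inputs}
Let $\varphi\in S'\otimes S$ be a purification of $\omega_0$. Given a code, we dilate decoder $k$ to an isometry from $B_k^n$ to $\hat A_k\otimes\hat F_k\otimes B_k'$, and write $\mathcal D$ for the tensor product of these isometries. It has weight at most 1.

The next lemma is the main step. It finds new inputs whose outputs are close to images of perfectly decodable vectors under one operator of small weight.

\begin{lemma}\label{l:blow}
For every $\gamma>0$ there are $\alpha\in(0,\gamma]$ and an integer $L$ such that the following holds for all large multiples $n$ of $L$. Suppose that a code of length $n$ has $\max_\omega P_s(\omega)\ge2^{-\alpha n}$. Then there are unit vectors $\chi_m\in F\otimes A^n$, vectors $u_m$ with $T_mu_m=u_m$ and $\|u_m\|\le1$, and an operator $N$ such that $\Psi_m=V_n(\varphi\otimes\chi_m)$ satisfies
\begin{equation}\label{e:blow}
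\E_m\|\Psi_m-Nu_m\|^2\le2^{-\alpha n},\qquad\operatorname{wt}(N)\le2^{\gamma n}.
\end{equation}
The operator $N$ does not depend on $m$ and acts as the identity on $F$.
\end{lemma}
\begin{IEEEproof}
\emph{Parameters.} Choose $\theta\in(0,1)$ with $d^{30\theta}\le2^{\gamma/2}$, and take $\beta$ from Lemma \ref{l:poly}. Choose $\delta\in(0,1)$ with
\[
2\delta^\theta\le2^{-\beta},\qquad(1+\delta)^2\le2^{\beta/4}.
\]
Take $L$, $\tilde V$ and $Z$ from Lemma \ref{l:blocks}, and put $\alpha=\min\{\gamma/6,\beta/(4L)\}$. With $n=tL$ we have $\alpha n\le\beta t/4$ and $t\le\theta n$.

\emph{The range projector.} Let $P_j$ be the projector $1-\tilde V\tilde V^\dagger$ on the $j$th copy of $Y$, and let $H=\sum_jP_j$. The eigenvalues of $H$ lie in $\{0,\dots,t\}$, and the projector on its kernel is $P=(\tilde V\tilde V^\dagger)^{\otimes t}$. For the polynomial of Lemma \ref{l:poly},
\begin{equation}\label{e:approx}
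\|p(H)-P\|\le2^{-\beta t}.
\end{equation}
Newton's interpolation formula gives $p(H)=\sum_{|J|\le\theta t}e_{|J|}\prod_{j\in J}P_j$, where $e_i$ is the $i$th forward difference of $p$ at $0$. Since $|p|\le1$ on $\{0,\dots,t\}$, we have $|e_i|\le2^i$. By (\ref{e:dim}), $\operatorname{wt}(P_j)\le d^{6L}$. Hence
\begin{equation}\label{e:wp}
\operatorname{wt}(p(H))\le4^td^{6\theta n}\le d^{8\theta n}.
\end{equation}

\emph{Good messages.} By linearity, the maximum of $P_s$ is attained at a pure state $\ket s$. Call $m$ good if, from this state, it succeeds with probability at least $2^{-\alpha n-1}$. At least a fraction $2^{-\alpha n-1}$ of the messages are good.

For a good $m$, consider the operator on $F\otimes A^n$ given by
\[
X_m=T_m\mathcal DZ\,(\ket s\otimes\tilde V^{\otimes t}).
\]
By (\ref{e:blocks}), for large $n$ its norm $\sigma_m$ satisfies
\begin{equation}\label{e:sigma}
\sigma_m\ge2^{-(\alpha n+1)/2}-2^{-\beta t}\ge\sigma,\qquad\text{where }\sigma=2^{-\alpha n/2-1}.
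\end{equation}
Take unit singular vectors $\zeta_m$ and $v_m$ with $X_m\zeta_m=\sigma_mv_m$ and $X_m^\dagger v_m=\sigma_m\zeta_m$. The first equation shows that $T_mv_m=v_m$. Applying $\tilde V^{\otimes t}$ to the second gives
\begin{equation}\label{e:sing}
\tilde V^{\otimes t}\zeta_m=\sigma_m^{-1}P\,\bra sZ^\dagger\mathcal D^\dagger v_m .
\end{equation}
Define an operator that does not depend on $m$ by
\[
N_0v=Z\big(\varphi\otimes p(H)\bra sZ^\dagger\mathcal D^\dagger v\big).
\]
Applying $\bra s$ and appending $\varphi$ are contractions of party $0$. So (\ref{e:blocks}) and (\ref{e:wp}) give $\operatorname{wt}(N_0)\le d^{30\theta n}\le2^{\gamma n/2}$. Replace $V_n$ by its approximation in (\ref{e:blocks}), substitute (\ref{e:sing}), and use (\ref{e:approx}). This yields
\begin{equation}\label{e:good}
\|V_n(\varphi\otimes\zeta_m)-\sigma_m^{-1}N_0v_m\|
\le2^{-\beta t}+\sigma^{-1}(1+\delta)^{2t}2^{-\beta t}\le3\cdot2^{-5\beta t/8}.
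\end{equation}

\emph{The other messages.} The good messages need not form a product set, so we cover the message group by translates of this set, as in Ahlswede's covering lemma \cite{Ahlswede}. Draw $\kappa=\lceil2^{2\alpha n}\rceil$ independent uniform shifts $g_1,\dots,g_\kappa$. For each $m$, the probability that no $m+g_i$ is good is at most $\exp(-2^{\alpha n-1})$. Fix shifts that leave at most this fraction of the messages uncovered.

Let $\Sigma_g$ add $a_k(g)$ to the register $\hat A_k$, for every $k$. It is a product of local unitaries, and $\Sigma_gT_m\Sigma_g^\dagger=T_{m+g}$. Give party $0$ a register $\mathbb C^\kappa$ and put
\[
N=\sigma^{-1}\sum_{i=1}^\kappa N_0\Sigma_{g_i}\otimes\bra i .
\]
For large $n$, $\operatorname{wt}(N)\le2^{3\alpha n}2^{\gamma n/2}\le2^{\gamma n}$. If $m$ is covered, choose $i$ such that $m'=m+g_i$ is good, and set
\[
\chi_m=\zeta_{m'},\qquad u_m=\frac{\sigma}{\sigma_{m'}}\,\Sigma_{g_i}^\dagger v_{m'}\otimes\ket i .
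\]
Then $T_mu_m=u_m$, $\|u_m\|\le1$ by (\ref{e:sigma}), and $Nu_m=\sigma_{m'}^{-1}N_0v_{m'}$. If $m$ is uncovered, take any $\chi_m$ and $u_m=0$. By (\ref{e:good}), the mean in (\ref{e:blow}) is at most $9\cdot2^{-5\alpha n}+\exp(-2^{\alpha n-1})$, which is at most $2^{-\alpha n}$ for large $n$.
\end{IEEEproof}

The same inputs now give tests for every receiver, in both bases.

\begin{lemma}\label{l:final}
In the setting of Lemma \ref{l:blow}, fix $k$, and let $(\ket{e_z})$ be either the standard basis or the Hadamard basis of $F_k$. There are projectors $\Pi_{a,z}$ on $B_k^n$ such that
\begin{equation}\label{e:final}
\sum_{a,z}\Pi_{a,z}\le2^{3\gamma n},\qquad
\E_m\sum_z\big\|\big(\proj{e_z}\otimes(1-\Pi_{a_k(m),z})\big)\Psi_m\big\|^2\le4\cdot2^{-\alpha n}.
\end{equation}
When $q_k=0$ the index $z$ is absent.
\end{lemma}
\begin{IEEEproof}
Apply Lemma \ref{l:tests} to $N$, with $\Omega_{a,z}=\proj a_{\hat A_k}\otimes\proj{e_z}_{\hat F_k}$ and $\tau=2^{-3\gamma n}$. Let $u_{m,z}=\proj{e_z}_{F_k}u_m$. The basis is real and $T_mu_m=u_m$, so $u_{m,z}$ is fixed by $\Omega_{a_k(m),z}$. Therefore
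\[
\sum_z\|(1-\Pi_{a_k(m),z})Nu_{m,z}\|^2\le2^{-\gamma n}\sum_z\|u_{m,z}\|^2\le2^{-\gamma n}.
\]
Since $N$ commutes with operators on $F_k$, the inner sum in (\ref{e:final}) is at most $2\|\Psi_m-Nu_m\|^2+2\cdot2^{-\gamma n}$. Now use (\ref{e:blow}) and $\alpha\le\gamma$.
\end{IEEEproof}

\section{Broadcast Channel with Classical Messages}\label{s:classical}
In this section all $q_k$ and all $Q_k$ are zero.

\subsection{A reliable code of the same length}
\begin{theorem}\label{t:amp}
(\emph{Amplification.}) Let $\gamma>0$, and take $\alpha$ and $L$ from Lemma \ref{l:blow}. Let $n$ be a large multiple of $L$, and suppose that a code with message sizes $M_I$ has $\max_\omega P_s(\omega)\ge2^{-\alpha n}$. Then there is a code of length $n$ with message sizes $M_I'=\lceil2^{-4\gamma n}M_I\rceil$ and
\[
\max_\omega P_e(\omega)\le dK\big(8+4\cdot2^{2^K}\big)2^{-\alpha n}.
\]
\end{theorem}
\begin{IEEEproof}
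For each $I$ draw $M_I'$ uniform elements $c_I(i)$ of $\mathbb Z_{M_I}$, all independent. To send the indices $(i_I)$, the sender uses $\chi_m$ with $m=(c_I(i_I))_I$. Receiver $k$ assigns to each index tuple $(i_I')_{I\ni k}$ the projector $\Pi_a$ of Lemma \ref{l:final} with $a=(c_I(i_I'))_{I\ni k}$. It applies the square-root measurement of this family.

Take the initial state $\omega_0$, and average (\ref{e:HN}) over the codebooks. The tuple $m$ is uniform, so the first term contributes at most $8\cdot2^{-\alpha n}$.

For the second term, condition on $m$. Consider the wrong tuples that differ from the true one exactly on a given nonempty collection $\mathcal J$ of sets $I\ni k$. There are $\prod_{I\in\mathcal J}(M_I'-1)$ of them. For each, the entries of $a$ in $\mathcal J$ are independent and uniform. The expected sum of their projectors is thus at most
\[
\prod_{I\in\mathcal J}\frac{M_I'-1}{M_I}\ \sum_a\Pi_a\le2^{-4\gamma n}2^{3\gamma n}\le2^{-\alpha n}.
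\]
There are at most $2^{2^K}$ choices of $\mathcal J$. Add the errors of the $K$ receivers, fix codebooks that are no worse than the average, and apply (\ref{e:mixed}).
\end{IEEEproof}

\subsection{Strong converse}
\begin{theorem}\label{t:classical}
If $\rr$ has all $Q_k=0$ and is weakly achievable, then $(1-\eta)\rr$ is achievable for every $\eta\in(0,1)$.
\end{theorem}
\begin{IEEEproof}
Delete any quantum registers from the given codes. Padding to a multiple of $L$ costs fewer than $L$ channel uses. So Theorem \ref{t:amp}, in which $\gamma$ is arbitrary, shows that the class of classical codes is amplifiable. Apply Lemma \ref{l:concat}.
\end{IEEEproof}

\section{Broadcast Channel with Classical and Quantum Messages}\label{s:quantum}
\subsection{A reliable code with a few extra bits}
We first allow the sender some noiseless classical bits. They will later be carried by the channel itself.

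\begin{theorem}\label{t:qamp}
(\emph{Amplification with extra bits.}) Let $\gamma>0$, and take $\alpha$ and $L$ from Lemma \ref{l:blow}. Let $n$ be a large multiple of $L$, put $b=\lceil4\gamma n\rceil$, and suppose that a code with parameters $(M_I),(q_k)$ has $\max_\omega P_s(\omega)\ge2^{-\alpha n}$. If the sender may also send $3b$ noiseless bits to each receiver, there is a code of length $n$ with parameters $(M_I)$ and $((q_k-2b)^+)$ such that
\[
\max_\omega P_e(\omega)\le96\,dK\,2^{-\alpha n}.
\]
\end{theorem}
\begin{IEEEproof}
Delete each register with $q_k\le2b$, and then apply Lemmas \ref{l:blow} and \ref{l:final}. Independently for each $k$, draw a uniformly random function $f_k$ from the values of $a_k$ to $\{0,1\}^b$ and a uniformly random invertible binary $q_k\times q_k$ matrix $G_k$.

The sender prepares $\chi_m$ and applies $\ket z\mapsto\ket{G_kz}$ to each remaining $F_k$. It measures the first $b$ qubits of $F_k$ in the standard basis, with outcome $s_k$, and the next $b$ in the Hadamard basis, with outcome $s_k'$. It keeps the other qubits as the new register $F_k'$, and sends $(f_k(a_k(m)),s_k,s_k')$ to receiver $k$. If $q_k=0$, only $f_k(a_k(m))$ is sent, and $z$ and $x$ are absent below. We analyze the code with initial state $\omega_0$.

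\emph{The standard basis.} Suppose first that all of $F_k$ is measured in the standard basis, with outcome $G_kz$, so that $s_k$ consists of the first $b$ bits of $G_kz$. Let receiver $k$ apply the square-root measurement of those projectors $\Pi_{a',z'}$ whose labels are consistent with $f_k(a_k(m))$ and $s_k$.

A given wrong label is consistent with probability at most $2^{-b}$. If $a'\ne a_k(m)$, this is due to $f_k$. If $z'\ne z$, it holds because $G_k(z-z')$ is a uniform nonzero vector. By (\ref{e:HN}) and (\ref{e:final}), the mean error in guessing $(a_k(m),z)$ is at most
\begin{equation}\label{e:twelve}
8\cdot2^{-\alpha n}+4\cdot2^{-b}2^{3\gamma n}\le12\cdot2^{-\alpha n}.
\end{equation}
In particular, the receiver guesses $a_k(m)$ and the standard-basis value of $F_k'$ with at most this error. This last event involves neither the second group of $b$ qubits of $F_k$ nor the other registers $F_j$. Its probability is therefore the same when those systems are measured as in the actual code.

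\emph{The Hadamard basis.} The map $\ket z\mapsto\ket{G_kz}$ sends the Hadamard label $x$ to $(G_k^{-1})^{\mathsf T}x$, and $(G_k^{-1})^{\mathsf T}$ is also a uniform invertible matrix. The same argument, with $s_k'$ in place of $s_k$, gives a measurement that guesses the Hadamard-basis value of $F_k'$ with mean error at most (\ref{e:twelve}).

Both measurements depend only on $f_k$, $G_k$ and the bits sent to receiver $k$. The receiver uses the channel that Lemma \ref{l:two} builds from them. Apply that lemma to the pure state obtained for each $m$ and each outcome of the sender's measurements, and average. The test of receiver $k$ fails with probability at most $96\cdot2^{-\alpha n}$. The $K$ tests commute, so the union bound applies. Fix $(f_k,G_k)_k$ no worse than the average and use (\ref{e:mixed}).
\end{IEEEproof}

\subsection{Strong converse}
\begin{theorem}\label{t:main}
(\emph{Exponential strong converse.}) Consider any forgetful quantum broadcast channel and any rate vector $\rr\notin\mathcal C$. There is $\alpha>0$ such that, for all large $n$, every code of length $n$ and rate at least $\rr$ satisfies
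\[
P_s(\omega)\le2^{-\alpha n}\quad\text{for every initial state }\omega .
\]
\end{theorem}
\begin{IEEEproof}
Let $\rr$ be weakly achievable. We must show that $\rr\in\mathcal C$. Delete all messages whose rate in $\rr$ is zero, and consider the class of codes in which these messages are absent. Call a receiver \emph{active} if it still has something to decode.

We claim that a positive rate of classical messages to any one active receiver $k$ is weakly achievable. If $R_I>0$ for some $I\ni k$, delete all other messages and ignore the other receivers. Otherwise $Q_k>0$. In that case fix the best $m$ and keep only the register $F_k$. Write a purification of the final state as $\sum_z\sqrt{\pi_z}\ket z_{F_k}\otimes\psi_z$, with unit vectors $\psi_z$. Let $p_z=\|\bra z_{\hat F_k}\psi_z\|^2$. Then
\[
P_s\le2^{-q_k}\Big\|\sum_z\sqrt{\pi_z}\,\bra z_{\hat F_k}\psi_z\Big\|^2
\le2^{-q_k}\Big(\sum_z\sqrt{\pi_zp_z}\Big)^2\le2^{-q_k}\sum_{z:\pi_z>0}p_z .
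\]
Now encode a uniform classical message $z$ by the input state conditioned on the value $z$ of $F_k$, arbitrarily if $\pi_z=0$, and decode by measuring $\hat F_k$. This code succeeds with probability at least the right-hand side. The claim follows.

By Theorem \ref{t:classical}, some rate $c>0$ is then achievable to each active receiver separately. Discard the worse half of the messages under $\omega_0$, and apply (\ref{e:mixed}) to each remaining message. This gives, for all large lengths, codes of rate at least $c/2$ whose error tends to zero uniformly in the message and in the initial state.

Append these codes, one after another, to the code of Theorem \ref{t:qamp}, and let them carry its extra bits. Inactive receivers need no bits. This takes at most $K\lceil6b/c\rceil$ further channel uses. They do not change the joint state of the earlier outputs and the sender's registers. The probability that some extra bit is decoded wrongly tends to zero, whatever state the memory is in, and the total error grows by at most this probability.

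The added length and the loss in each $q_k$ are $O(\gamma n)+O(1)$, where the constant in the first term does not depend on $\gamma$. Since $\gamma$ is arbitrary, the class is amplifiable. Lemma \ref{l:concat} gives $\rr\in\mathcal C$.
\end{IEEEproof}

\section{Applications}\label{s:app}
Theorem \ref{t:main} implies that the capacity region is unchanged under each of the following relaxations, or all of them together:
\begin{enumerate}
\item the error is only required to stay below a fixed $\epsilon<1$;
\item codes are only required for infinitely many lengths;
\item the initial state of the memory is known, or is chosen by the code designer.
\end{enumerate}
We describe three families of channels to which this applies.

\subsection{Memoryless broadcast channels}
Taking $\dim S=1$ gives the exponential strong converse for every finite-dimensional memoryless quantum broadcast channel. Degradedness is not needed, the input may be quantum, and any pattern of common and individual classical messages is allowed. In particular, the strong converse property proved in \cite{CDR} for degraded classical-quantum channels holds for all broadcast channels. We do not obtain the explicit finite-length bounds of that paper.

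\subsection{Point-to-point channels with memory}
Let $K=1$. Kretschmann and Werner \cite{KW} proved that the classical capacity of a forgetful channel is its regularized Holevo information, and that its quantum capacity is its regularized coherent information. By Theorem \ref{t:main}, the probability of correct decoding decays exponentially above the first value, and the entanglement fidelity decays exponentially above the second. The same holds outside the region for simultaneous classical and quantum transmission.

\subsection{Finite-state channels}
Let $(S_i)$ be an irreducible aperiodic Markov chain on a finite set, and let the $i$th use apply a quantum broadcast channel selected by $S_{i-1}$. Then $\Gamma_\ell$ discards the inputs and runs the chain for $\ell$ steps. Condition (\ref{e:forget}) holds with $\Gamma'$ the channel that prepares the stationary distribution.

Next consider a finite-state broadcast channel with classical inputs, whose state may be affected by the inputs and whose outputs are classical or quantum. Let $\Gamma'$ run it from a fixed state $s_0$. The norm in (\ref{e:forget}) is then
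\[
\max_{s,x^\ell}\sum_{s'}\big|\Pr(S_\ell=s'\mid x^\ell,S_0=s)-\Pr(S_\ell=s'\mid x^\ell,S_0=s_0)\big| .
\]
It tends to zero exactly when the channel is indecomposable in Gallager's sense \cite{Gallager}. Theorem \ref{t:main} thus covers both families.

Some assumption on the memory is necessary. Suppose that the memory is a uniform bit that never changes and selects between a noiseless channel and a useless one. Then no positive rate is achievable, yet a code of full rate succeeds with probability at least $1/2$.

\section{Conclusions and Future Directions}
We have proved the exponential strong converse for classical and quantum messages over every forgetful quantum broadcast channel. The argument changes the inputs of an unreliable code so that all its outputs arise from perfectly decodable vectors through one operator of small weight. Each receiver can then undo the effect of that operator at a small cost in rate.

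The proof depends on having a single sender who may choose any input state. With several senders, the singular vector in (\ref{e:sing}) need not be a product state. With feedback or shared entanglement, it need not be a state that the sender can prepare. We leave these cases open, as well as the value of the best exponent.

\end{document}
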